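\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\newcommand{\ind}{\mathop{\mathpalette\Ind{}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\K}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\MM}{\overline{M}}
\newcommand{\dn}{\mathord{\downarrow}}
\newcommand{\eq}{^{\mathrm{eq}}}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\stp}{stp}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\proj}{proj}
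\DeclareMathOperator{\SU}{SU}

\title{The ample hierarchy is strict for $\omega$-categorical stable theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that an $\omega$-categorical stable theory need not be CM-trivial. For every $n\geq1$ we construct an $\omega$-categorical analogue of the free pseudospace which is stable, $n$-ample and not $(n+1)$-ample. In infinite dimension we obtain an $\omega$-categorical stable theory which is $n$-ample for all $n$. We also prove that an $\omega$-categorical supersimple theory has finite SU-rank unless it is $n$-ample for all $n$.
\end{abstract}

\section{Introduction}

The ample hierarchy of Pillay and Evans \cite{Pi,Ev} measures how complicated forking can be. A stable theory is one-based if and only if it is not $1$-ample, and CM-trivial if and only if it is not $2$-ample. An $\omega$-categorical superstable theory is one-based by \cite{La,CHL}. Hrushovski's pseudoplane \cite{Hr88} is $\omega$-categorical, stable and $1$-ample, but it is CM-trivial. This left the question whether an $\omega$-categorical stable theory can be $2$-ample. Palac\'\i n \cite{Pa} recorded that all $\omega$-categorical simple theories known at the time were CM-trivial, and that a substantial change in Hrushovski's construction seemed necessary to get any others. We know of no stable example found since.

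Without $\omega$-categoricity there are many examples. Baudisch and Pillay \cite{BP} gave a $2$-ample theory without fields, and Evans \cite{Ev} gave one which is $n$-ample for all $n$. Tent \cite{Te} and, independently, Baudisch, Martin-Pizarro and Ziegler \cite{BMZ} separated the levels of the hierarchy by means of free pseudospaces. A free pseudospace has pairs of vertices at every finite distance, so it is far from $\omega$-categorical.

In Section~\ref{sec:construction} we construct $\omega$-categorical stable theories $T_n$ for $1\leq n\leq\omega$. In Section~\ref{sec:ample} we show that for finite $n$ the theory $T_n$, whose language is finite, is $n$-ample and not $(n+1)$-ample, and that $T_\omega$ is $n$-ample for all $n$.

The geometric idea is that of \cite{Te}. We amalgamate geometries freely, subject only to the transitivity of incidence, and we analyse them residue by residue. Flags then witness ampleness, and projections show that their length bounds it. To make algebraic closures uniformly finite we use a control function and generic irrational weights. This device is due to Hrushovski \cite{Hr88}; see \cite{Wa94,BBHS} for accounts, including the use of Baire category.

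The obstacle to combining the two is that such amalgams create new incidences, so a predimension counting incidences is not additive. For points, lines and planes, M\"uller and Tent \cite{MT} used a correction term counting flags in their $2$-ample structure of finite Morley rank. We define the predimension on order ideals instead of on finite sets. There it is modular, and one function serves for the whole geometry and for all its lower residues. The formula is the inclusion--exclusion sum familiar from flatness \cite{Hr93} and from Mason's $\alpha$-function (see \cite{Ev11}).

In the last section we turn to the conjecture that $\omega$-categorical supersimple theories have finite SU-rank (see \cite[p.~205]{Wa} and \cite{Ko}). Evans and Wagner \cite{EW} proved it for CM-trivial theories. We do not settle the conjecture, but we prove it at every finite level of the hierarchy.

Standard facts on stable and simple theories can be found in \cite{TZ,Wa}.

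\section{Construction and results}\label{sec:construction}

Fix $n$ with $1\leq n\leq\omega$ and put $\Lambda=\{j<\omega\colon j\leq n\}$. The language $L_n$ has sorts $V_j$ for $j\in\Lambda$ and a binary relation $\prec$ between $V_i$ and $V_j$ whenever $i<j$. For finite $n$ the sorts can be replaced by predicates. A one-sorted form for $n=\omega$ is given in Corollary~\ref{c:onesorted}.

We consider $L_n$-structures $P$, possibly with empty sorts, in which $\prec$ is transitive. The elements of $V_j$ are the vertices of \emph{level} $j$, and a \emph{flag} is a finite chain. We use a formal symbol $\top$, of level $\infty$, lying above all vertices. For $y\in P\cup\{\top\}$ the \emph{residue} of $y$ is $R(y)=\{x\in P\colon x\prec y\}$.

For $X\subseteq P$ let $\dn X$ be the set of vertices $z$ with $z\preceq x$ for some $x\in X$, and let $\max X$ be the set of maximal elements of $X$. If the levels in $X$ are bounded, then $X\subseteq\dn\max X$.

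\begin{definition}
\begin{enumerate}
\item An \emph{ideal} of $P$ is a set $\dn Y$ with $Y$ finite, possibly empty.
\item We call $P$ a \emph{space} if $\dn x\cap\dn y$ is an ideal for all $x,y\in P$.
\item A subset $A$ of a space is a \emph{subspace} if $\max(\dn x\cap\dn y)\subseteq A$ for all $x,y\in A$.
\end{enumerate}
\end{definition}

The ideals of a space are closed under finite unions and intersections. A subspace is itself a space, and a subspace of a subspace is a subspace. If $x,y$ are incomparable, the vertices in $\dn x\cap\dn y$ have smaller level than both. By downward induction on the level, the subspace generated by a finite set is therefore finite.

Let $A$ be a subspace of $P$ and $z\in P$. The set $\{a\in A\colon z\preceq a\}$ is downward directed. If it is nonempty, it thus has a least element, which we call $z^A$. Otherwise we put $z^A=\top$. We also write $A_y=\dn(A\cap R(y))$. Note that for $y\in A\cup\{\top\}$ and $z\prec y$ we have
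\begin{equation}\label{eq:layer}
z\in A_y\iff z^A\neq y.
\end{equation}

Call a finitely supported vector $v\in\Z^\Lambda$ \emph{positive} if it is nonzero and its last nonzero entry is positive.

\begin{lemma}\label{l:chi}
For every ideal $I$ of a space $P$ there is a unique finitely supported function $\nu_I\colon P\to\Z$ such that $\sum_{x\succeq z}\nu_I(x)$ is $1$ for $z\in I$ and $0$ for $z\notin I$. The vectors $\chi(I)=\bigl(\sum_{x\in V_j}\nu_I(x)\bigr)_{j\in\Lambda}$ have the following properties:
\begin{enumerate}
\item $\chi(I\cup J)+\chi(I\cap J)=\chi(I)+\chi(J)$, and $\chi(\dn x)$ is the $j$-th unit vector for $x\in V_j$.
\item If $A$ is a subspace and $Y\subseteq A$ is finite, then $\chi(\dn Y)$ is the same whether computed in $A$ or in $P$.
\item If $J\subsetneq I$, then $\chi(I)-\chi(J)$ is positive.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z\subseteq I$ be the subspace generated by $\max I$. Put $\nu_I=0$ outside $Z$, and define $\nu_I$ on $Z$ by downward induction on the level so that the required identity holds for $z\in Z$. For $z\in I$ the elements of $Z$ above $z$ are those above $z^Z$, and for $z\notin I$ there are none. So the identity holds everywhere.

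If $\nu\neq0$ is finitely supported and $z$ has maximal level in its support, then $\sum_{x\succeq z}\nu(x)=\nu(z)$. This gives uniqueness. Applied to $\nu_I-\nu_J$, it gives~3. Finally, 1 and 2 follow from uniqueness, since $Z\subseteq A$ in the situation of~2.
\end{proof}

Next we choose weights. For $s\geq1$ let $E_s$ be the finite set of positive vectors $v$ with $|v_j|\leq 4s$ for all $j$ and $v_j=0$ for $j\geq s$. Given $w$ in the product of real intervals $\prod_{j\in\Lambda}(j+1,j+2)$, put
\[
\gamma(s)=\min\bigl(\{1\}\cup\{v\cdot w\colon v\in E_s,\ v\cdot w>0\}\bigr),
\qquad
F(s)=\sum_{i\geq1,\ 3^i\leq s}\gamma(3^i).
\]
Then $\gamma$ is nonincreasing, $F$ is nondecreasing, $F(s)\leq s$, and
\begin{equation}\label{eq:F}
F(3s)\leq F(s)+\gamma(s)\quad\text{for }s\geq1.
\end{equation}

\begin{lemma}\label{l:weights}
We can choose $w$ so that the $w_j$ are linearly independent over $\Q$ and $F$ is unbounded.
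\end{lemma}

\begin{proof}
Linear independence holds on a comeagre set. By Baire's theorem it suffices to find, for every integer $N\geq 1$ and every nonempty open set $U$, a nonempty open subset of $U$ on which $\sup F\geq N$.

Choose $u\in U$ whose entries are rational with a common denominator $q$, and put $s=3^{2qN}$. Let $\varepsilon_j=(4s+1)^j$ for $j<s$ and $\varepsilon_j=0$ otherwise. Then $v\cdot\varepsilon>0$ for all $v\in E_s$. For each $v\in E_s$ we have $v\cdot u\leq0$ or $v\cdot u\geq 1/q$. Hence for small $t>0$ the point $w=u-t\varepsilon$ lies in $U$ and satisfies
\[
v\cdot w<0\quad\text{or}\quad v\cdot w>1/(2q)\qquad\text{for every }v\in E_s.
\]
This is an open condition on $w$, and it implies $F(s)\geq N$.
\end{proof}

We fix such a $w$ and define the \emph{predimension} of an ideal by $\delta(I)=\chi(I)\cdot w$. For $x\in V_j$ we write $w(x)=w_j=\delta(\dn x)$. By Lemma~\ref{l:chi}, $\delta$ is modular:
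\[
\delta(I\cup J)+\delta(I\cap J)=\delta(I)+\delta(J).
\]
Moreover, by the choice of $w$,
\begin{equation}\label{eq:distinct}
\delta(J)\neq\delta(I)\quad\text{whenever }J\subsetneq I.
\end{equation}
The \emph{size} $s(I)$ is the least $s\geq 0$ such that $|\max I|\leq s$, all entries of $\chi(I)$ have absolute value at most $s$, and all vertices of $I$ have level less than $s$.

\begin{definition}
Let $\K_n$ be the class of spaces, finite or infinite, in which every ideal $I$ satisfies
\begin{enumerate}
\item[$(K1)$] $\delta(I)\geq w(x)$ for all $x\in I$, and
\item[$(K2)$] $\delta(I)\geq F(s(I))$.
\end{enumerate}
\end{definition}

The class $\K_n$ is closed under subspaces. It contains all flags, because the $w_j$ increase and $w_j>j+1\geq F(j+1)$.

\begin{remark}\upshape\label{r:bound}
Since $F$ is unbounded, a bound on $\delta(I)$ gives a bound on $s(I)$ which is uniform in $\K_n$. In particular, $\delta$ takes only finitely many values below any given number.

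As $\delta$ is nonnegative and modular, we have $\delta(\dn Y)\leq\sum_{y\in Y}w(y)$ and $\delta(\dn x\cap\dn y)\leq w(x)+w(y)$. It follows that the cardinality of the subspace generated by a finite set $Y$ is bounded in terms of $|Y|$ and the levels occurring in $Y$.
\end{remark}

\begin{definition}
Let $P\in\K_n$. An ideal $I$ is \emph{tight} over a finite set $Y\subseteq I$ if $\delta(I)<\delta(J)$ for all ideals $J$ with $Y\subseteq J\subsetneq I$. A subspace $A$ is \emph{strong} in $P$, written $A\leq P$, if $\max I\subseteq A$ for every ideal $I$ which is tight over a finite subset of $A$.
\end{definition}

Intersections and directed unions of strong subspaces are strong. So every $X\subseteq P$ lies in a smallest strong subspace $\cl(X)$, which is the union of the closures of the finite subsets of $X$. We need two other descriptions of strong subspaces.

\begin{lemma}\label{l:trace}
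A subspace $A$ of $P\in\K_n$ is strong if and only if for every ideal $I$ of $P$ the set $I\cap A$ is an ideal of $A$ with $\delta(I\cap A)\leq\delta(I)$.
\end{lemma}

\begin{proof}
Suppose $A\leq P$ and let $Y$ be a finite subset of $\max(I\cap A)$. Choose an ideal $J$ with $Y\subseteq J\subseteq I$ and $\delta(J)$ minimal. By \eqref{eq:distinct}, $J$ is tight over $Y$. So $\max J\subseteq I\cap A$, and hence $Y\subseteq\max J$. Since $\delta(J)\leq\delta(I)$, Remark~\ref{r:bound} bounds $|Y|$. Thus we may take $Y=\max(I\cap A)$. Then $J=\dn Y$ and $\delta(I\cap A)=\delta(J)\leq\delta(I)$.

Conversely, assume the condition and let $I$ be tight over $Y\subseteq A$. The ideal $J=\dn(I\cap A)$ satisfies $Y\subseteq J\subseteq I$ and $\delta(J)\leq\delta(I)$. So $J=I$ and $\max I\subseteq A$.
\end{proof}

It follows that $\leq$ is transitive, and that $A\leq P$ implies $A\leq B$ for every subspace $B$ of $P$ containing $A$. The empty set is strong, and by $(K1)$ so is every flag.

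The second description looks at one residue at a time. Let $y\in P\cup\{\top\}$ and let $J\subseteq R(y)$ be an ideal. Among the ideals between $J$ and $R(y)$, those of least predimension are closed under intersection by modularity. By \eqref{eq:distinct} there is only one. We call it the \emph{hull} $h_y(J)$.

The hull of $\dn Y$ is tight over $Y$. If $K=h_y(J)$ and $I\subseteq R(y)$ is any ideal, then $\delta(I\cup K)\geq\delta(K)$, and so
\begin{equation}\label{eq:hull}
\delta(I\cap K)\leq\delta(I).
\end{equation}
Taking $I=h_y(J')$ with $J'\subseteq J$ shows that $h_y$ is monotone. It is clearly idempotent.

\begin{lemma}\label{l:local}
A subspace $A$ of $P\in\K_n$ is strong if and only if $h_y(J)\subseteq A_y$ for all $y\in A\cup\{\top\}$ and all ideals $J\subseteq A_y$.
\end{lemma}

\begin{proof}
Suppose $A\leq P$. Any ideal $J\subseteq A_y$ lies in $\dn Y$ for some finite $Y\subseteq A\cap R(y)$. The hull $h_y(\dn Y)$ contains $h_y(J)$ and, being tight over $Y$, is generated by elements of $A\cap R(y)$.

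For the converse let $I$ be tight over $Y\subseteq A$ and suppose that $X=\max I\setminus A$ is nonempty. Choose $y$ of maximal level among the $x^A$ with $x\in X$. Put
\[
X'=\{x\in X\colon x^A=y\},\qquad I_1=\dn X',\qquad I_2=\dn\bigl((\max I\setminus X')\cup Y\bigr).
\]
Then $I=I_1\cup I_2$ and $I_1\subseteq R(y)$.

We claim that $I_1\cap I_2\subseteq A_y$. Otherwise, by \eqref{eq:layer}, some $z$ with $z^A=y$ lies below both a vertex $x_1\in X'$ and a vertex $x_2\in(\max I\setminus X')\cup Y$. Then $y\preceq x_2^A$. If $x_2\in A$, this gives $x_1\prec y\preceq x_2$, although $x_1$ is maximal in $I$. If $x_2\notin A$, then $x_2\in X$ and the choice of $y$ gives $x_2\in X'$. Both are impossible, so the claim holds.

By assumption $K=h_y(I_1\cap I_2)$ is contained in $A_y$, so it is disjoint from $X'$. The ideal $I'=(I_1\cap K)\cup I_2$ therefore satisfies $Y\subseteq I'\subsetneq I$. By \eqref{eq:hull},
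\[
\delta(I')=\delta(I_1\cap K)+\delta(I_2)-\delta(I_1\cap I_2)\leq\delta(I).
\]
This contradicts tightness.
\end{proof}

\begin{proposition}\label{p:finite}
Let $X$ be a finite subset of $P\in\K_n$. Then $\cl(X)$ is finite. Its cardinality and its levels are bounded in terms of $|X|$ and the levels occurring in $X$.
\end{proposition}

\begin{proof}
For a finite subspace $A$ call $y\in A\cup\{\top\}$ \emph{settled} if $h_y(A_y)=A_y$. By Lemma~\ref{l:local} it suffices to find a suitably bounded subspace containing $X$ in which every $y$ is settled.

Start with the subspace $A$ generated by $X\cup\max h_\top(\dn X)$. It lies in $h_\top(\dn X)$, so $\top$ is settled. Its cardinality and levels are bounded by Remark~\ref{r:bound}.

If some vertex of $A$ is not settled, take one, $y$, of maximal level. Put $K=h_y(A_y)$ and let $A'$ be the subspace generated by $A\cup\max K$. Since $A\cup K$ is a subspace, $A'\setminus A\subseteq K\subseteq R(y)$. Thus $A'_y=K$, and $y$ is settled in $A'$.

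Let $y'\in A\cup\{\top\}$ be different from $y$ and of level at least that of $y$. Any $z\in A'\setminus A$ has $z^A\preceq y$, so $z^A\neq y'$. Hence $A'_{y'}=A_{y'}$ by \eqref{eq:layer}, and $y'$ remains settled if it was settled before.

So we can go down through the levels, using at most one step for each vertex of the current level and adding only vertices of lower level. In each step $\delta(K)\leq\sum_{a\in A}w(a)$. By Remark~\ref{r:bound}, $|A'|$ is bounded in terms of $|A|$ and the levels in $A$. This gives the required bound.
\end{proof}

Suppose that $A\leq B,C$ and $B\cap C=A$. The \emph{free amalgam} $B\otimes_AC$ is the set $B\cup C$ ordered by the transitive closure of the two orders. It induces the given orders on $B$ and $C$. A vertex of $B$ is comparable with a vertex of $C$ exactly if some vertex of $A$ lies weakly between them.

\begin{lemma}\label{l:amalgam}
Let $B,C\in\K_n$ and $A\leq B,C$. Then $D=B\otimes_AC$ belongs to $\K_n$, and $B$ and $C$ are strong in $D$.
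\end{lemma}

\begin{proof}
For $c\in C$ the vertices of $B$ below $c$ are those below an element of $A\cap\dn c$. By Lemma~\ref{l:trace} they form an ideal of $B$. By symmetry, a downward closed subset of $D$ is an ideal if and only if its intersections with $B$ and $C$ are ideals of $B$ and $C$. Hence $D$ is a space. If $c\in C$ lies below $b,b'\in B$, then so does $c^A$. So $B$ is a subspace of $D$, and likewise $C$ and $A$ are.

Let $I$ be a nonempty ideal of $D$ and put $I_X=\dn(I\cap X)$ for $X=A,B,C$. These ideals satisfy $(K1)$ and $(K2)$ by Lemma~\ref{l:chi}. We have $I_B\cup I_C=I$ and $I_B\cap I_C=I_A$, so
\[
\chi(I)=\chi(I_B)+\chi(I_C)-\chi(I_A).
\]
By Lemma~\ref{l:trace}, $\delta(I_A)\leq\delta(I_B)$ and $\delta(I_A)\leq\delta(I_C)$. Therefore $\delta(I_X)\leq\delta(I)$ for all three $X$. This proves $(K1)$.

For $(K2)$ choose $X$ with $s=s(I_X)$ maximal. Then $s(I)\leq3s$, and all levels in $I$ are less than $s$. We may assume $I_X\neq I$. Then $\chi(I)-\chi(I_X)$ lies in $E_s$ by Lemma~\ref{l:chi}, and $\delta(I)>\delta(I_X)$. Using \eqref{eq:F} we get
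\[
\delta(I)\geq\delta(I_X)+\gamma(s)\geq F(s)+\gamma(s)\geq F(3s)\geq F(s(I)).
\]
So $D\in\K_n$, and $B,C\leq D$ by Lemma~\ref{l:trace}.
\end{proof}

The finite members of $\K_n$ thus have a Hrushovski limit $M_n$. It is the union of a countable $\leq$-chain of finite members of $\K_n$. It lies in $\K_n$, and the members of the chain are strong in it, by Lemmas~\ref{l:chi} and~\ref{l:trace}. Every finite member of $\K_n$ embeds strongly into $M_n$, and every isomorphism between finite strong subspaces extends to an automorphism. Let $T_n$ be the theory of $M_n$.

\begin{theorem}\label{t:categorical}
The theory $T_n$ is $\omega$-categorical.
\end{theorem}

\begin{proof}
The orbit of a finite tuple is determined by the isomorphism type of its closure with the tuple marked. By Proposition~\ref{p:finite} there are finitely many orbits on each finite product of sorts.
\end{proof}

From now on we work in a monster model $\MM$ of $T_n$, and subsets of $\MM$ are small unless they are ideals, residues or downward closures.

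\begin{proposition}\label{p:types}
We have $\MM\in\K_n$, and the following hold:
\begin{enumerate}
\item Every isomorphism between strong subspaces of $\MM$ is elementary.
\item If $A\leq\MM$ and $A\leq P\in\K_n$ with $P$ small, then $P$ embeds strongly into $\MM$ over $A$.
\item $\acl(X)=\cl(X)$ for all $X\subseteq\MM$.
\end{enumerate}
\end{proposition}

\begin{proof}
The bounds on the number of generators of $\dn x\cap\dn y$ from Remark~\ref{r:bound} are first order statements. Given these, the subspace generated by a tuple $\bar x$ has bounded cardinality, and it determines $\chi(\dn\bar x)$. Hence $\K_n$ is an elementary class.

A failure of $I$ to be tight is witnessed by an ideal of predimension at most $\delta(I)$. An ideal which is tight over $Y$ has predimension at most $\delta(\dn Y)$. So only ideals of bounded size are involved in saying that $\bar x$ enumerates a strong subspace, and this is expressed by one formula throughout $\K_n$.

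Therefore 1 passes from $M_n$ to $\MM$ for finite subspaces. The general case follows, because every member of $\K_n$ is the directed union of its finite strong subspaces. For the same reason, compactness gives a strong embedding of $P$ into $\MM$. By 1 we can compose it with an automorphism so that it fixes $A$. This proves 2.

Proposition~\ref{p:finite} gives $\cl(X)\subseteq\acl(X)$. If $z\notin A=\cl(X)$, embed free amalgams of more and more copies of $\cl(Az)$ strongly over $A$. By 1 this shows that $z$ has infinitely many conjugates over $A$.
\end{proof}

For $B\leq\MM$ and a vertex $z\notin B$ we define the \emph{projection}
\[
\proj(z/B)=\max(B\cap\dn z)\cup\bigl(\{z^B\}\setminus\{\top\}\bigr).
\]
This subset of $B$ is finite by Lemma~\ref{l:trace}. Together with the level of $z$ it determines all incidences between $z$ and $B$. The main step towards stability is the next lemma.

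\begin{lemma}\label{l:countable}
If $B\leq\MM$ and $X$ is finite, then $\cl(BX)\setminus B$ is countable.
\end{lemma}

\begin{proof}
For $y\in\MM\cup\{\top\}$ let $\HH_y$ be the family of hulls $h_y(\dn Y)$ with $Y\subseteq B\cap R(y)$ finite. This family is directed. Its members are generated by elements of $B$, so its union is $B_y$.

\medskip\noindent
{\bf Claim 1:} \emph{For every vertex $z$ the set $N(z)=\bigcup_{b\in B}\max(\dn z\cap\dn b)\setminus B$ is finite.}

\medskip\noindent
\emph{Proof of Claim 1:} We use induction on the level of $z$. If $z\in B$, then $N(z)$ is empty. Otherwise put $y=z^B$, so that $\dn z\subseteq R(y)$ and $z\notin B_y$. By \eqref{eq:hull} we have $\delta(\dn z\cap K)\leq w(z)$ for all $K\in\HH_y$. So these ideals have boundedly many maximal elements. Their directed union $\dn z\cap B_y$ is then generated by finitely many vertices $z_1,\ldots,z_r\prec z$.

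Let $b\in B$ with $z\not\preceq b$. Any $u\in\dn z\cap\dn b$ has $u^B\preceq b$, whence $u^B\neq y$ and $u\in B_y$. So $\dn z\cap\dn b=\bigcup_i(\dn z_i\cap\dn b)$. It follows that $N(z)\subseteq\{z\}\cup\bigcup_iN(z_i)$.

\medskip\noindent
{\bf Claim 2:} \emph{For every $y\in\MM\cup\{\top\}$ and every ideal $J\subseteq R(y)$ there is a countable set $N(y,J)\subseteq R(y)$ such that $h_y(J\cup K)\subseteq\dn N(y,J)\cup B_y$ for all $K\in\HH_y$.}

\medskip\noindent
\emph{Proof of Claim 2:} For $K\in\HH_y$ put $K^*=h_y(J\cup K)$ and $\varphi(K)=\delta(K^*)-\delta(K)$. Since $K$ is a hull, $\varphi(K)\geq0$. Choose $K_i\in\HH_y$, $i<\omega$, such that $\varphi(K_i)$ converges to $\inf\varphi$. Let $N(y,J)=\bigcup_i\max K_i^*$.

Suppose that the claim fails for $K$. By Remark~\ref{r:bound} there is $\varepsilon>0$ such that $\delta$ takes no value strictly between $\delta(K^*)$ and $\delta(K^*)+\varepsilon$. Fix $i$ with $\varphi(K_i)<\inf\varphi+\varepsilon$. Choose $L\in\HH_y$ containing $K\cup K_i$ and put $U=K_i^*\cup L$. As $K_i^*\cap L$ contains the hull $K_i$, we have
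\[
\delta(U)-\delta(L)=\delta(K_i^*)-\delta(K_i^*\cap L)\leq\varphi(K_i).
\]
The ideal $K^*\cap U$ contains $J\cup K$ and is properly contained in $K^*$. So $\delta(K^*\cap U)\geq\delta(K^*)+\varepsilon$, which means that $\delta(K^*\cup U)\leq\delta(U)-\varepsilon$. Since $J\cup L\subseteq K^*\cup U\subseteq R(y)$, we obtain $\varphi(L)\leq\varphi(K_i)-\varepsilon<\inf\varphi$, a contradiction.

\medskip
Now choose a countable set $E\supseteq X$ with the following closure properties. For $z,z'\in E$ it contains $\max(\dn z\cap\dn z')$ and $N(z)$, and it contains $z^B$ unless $z^B=\top$. For $y\in E\cup\{\top\}$ and finite $Y\subseteq E\cap R(y)$ it contains $N(y,\dn Y)$.

Then $A=B\cup E$ is a subspace, and we check the condition of Lemma~\ref{l:local}. If $y\in E\cup\{\top\}$, every ideal contained in $A_y$ lies in some $\dn Y\cup K$ with $Y\subseteq E\cap R(y)$ finite and $K\in\HH_y$. Its hull lies in $A_y$ by Claim~2. If $y\in B\setminus E$, then $z^B\neq y$ for all $z\in E$. So $A_y=B_y$ by \eqref{eq:layer}, and the condition holds because $B$ is strong. Hence $\cl(BX)\subseteq B\cup E$.
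\end{proof}

\begin{theorem}\label{t:stable}
The theory $T_n$ is stable.
\end{theorem}

\begin{proof}
Let $B\leq\MM$ be infinite and let $\bar x$ be a finite tuple. By Proposition~\ref{p:types}, $\tp(\bar x/B)$ is determined by the isomorphism type of $(\cl(B\bar x),\bar x)$ over $B$. This is given by the countable structure $\cl(B\bar x)\setminus B$, the projections of its vertices to $B$, and the position of $\bar x$. So there are at most $|B|^{\aleph_0}$ types over $B$.
\end{proof}

\begin{proposition}\label{p:forking}
Let $A\subseteq B,C$ be strong in $\MM$. Then $B\ind_AC$ if and only if $B\cap C=A$ and $B\cup C$ is the free amalgam $B\otimes_AC$ and is strong in $\MM$. Types over strong subspaces are stationary.
\end{proposition}

\begin{proof}
Fix $A$ and $B$. For any strong $C\supseteq A$ form the free amalgam over $A$ of $C$ and a copy of $B$, and embed it strongly into $\MM$ over $C$. Let $p_C$ be the type of the copy of $B$ over $C$. By Lemma~\ref{l:amalgam} and Proposition~\ref{p:types}, this type is well defined and extends $\tp(B/A)$. If $A\subseteq C'\leq C$, then
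\[
B\otimes_AC'\ \leq\ (B\otimes_AC')\otimes_{C'}C\ =\ B\otimes_AC,
\]
so $p_{C'}\subseteq p_C$. The union of the $p_C$ is thus an $A$-invariant global type, and it does not fork over $A$. By stability all global nonforking extensions of $\tp(B/A)$ are conjugate over $A$, so it is the only one.
\end{proof}

We will use this in the following form.

\begin{corollary}\label{c:forking}
Let $A\subseteq C$ be strong in $\MM$, let $\bar x$ be a tuple and put $W=\cl(C\bar x)\setminus C$. Then $\bar x\ind_AC$ if and only if
\begin{enumerate}
\item $A\cup W$ is strong and contains $\bar x$, and
\item $\proj(z/C)\subseteq A$ for all $z\in W$.
\end{enumerate}
\end{corollary}

\begin{proof}
Condition 2 says exactly that every incidence between $W$ and $C$ passes through $A$. If $\bar x\ind_AC$, apply Proposition~\ref{p:forking} to $B=\cl(A\bar x)$. Since $B\cup C$ is strong, $B=A\cup W$. For the converse apply it to $B=A\cup W$.
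\end{proof}

\begin{corollary}\label{c:wei}
The theory $T_n$ weakly eliminates imaginaries.
\end{corollary}

\begin{proof}
If the conditions of Corollary~\ref{c:forking} hold for two strong subspaces of $C$, they hold for their intersection.

Let $e=f(a)$ be an imaginary, where $a$ is a real tuple and $f$ is $\emptyset$-definable. Choose realizations $a_1,a_2$ of $\stp(a/e)$ such that $a,a_1,a_2$ are independent over $e$. Then $f(a_i)=e$, so $a$ is independent from $C=\cl(a_1a_2)$ over each $\cl(a_i)$. Hence $a\ind_AC$ for the finite set $A=\cl(a_1)\cap\cl(a_2)$.

From $a_1\ind_ea_2$ we get $A\subseteq\acl\eq(e)$. From $a\ind_Aa_1$ we get $e\in\acl\eq(A)$. As $\tp(a/A)$ is stationary, so is $\tp(e/A)$, and therefore $e\in\dcl\eq(A)$.
\end{proof}

\section{Ampleness}\label{sec:ample}

We use the definition from \cite{Ev}, in the form given in \cite{BMZ}. We abbreviate $a_0\ldots a_{i-1}$ by $a_{<i}$.

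\begin{definition}\label{d:ample}
A stable or supersimple theory is \emph{$m$-ample} if, over some set of parameters, there are imaginaries $a_0,\ldots,a_m$ such that
\begin{enumerate}
\item $\acl\eq(a_{<i}a_i)\cap\acl\eq(a_{<i}a_{i+1})=\acl\eq(a_{<i})$ for $0\leq i<m$;
\item $a_{i+1}\ind_{a_i}a_{<i}$ for $0<i<m$;
\item $a_m$ forks with $a_0$.
\end{enumerate}
\end{definition}

By transitivity, condition 2 implies $a_m\ind_{a_i}a_{<i}$ for all $i$. This weaker condition is the one used in \cite{Te}. It is all we need for Theorem~\ref{t:notample}, so the results of this section hold for both versions.

\begin{theorem}\label{t:ample}
The theory $T_n$ is $m$-ample for every finite $m$ with $1\leq m\leq n$. Every flag $x_0\prec\ldots\prec x_m$ is a witness.
\end{theorem}

\begin{proof}
Every subset of the flag is a flag, hence strong, hence algebraically closed. Together with Corollary~\ref{c:wei} this gives condition 1. The flag $\{x_0,\ldots,x_{i+1}\}$ is the free amalgam of $\{x_0,\ldots,x_i\}$ and $\{x_i,x_{i+1}\}$ over $\{x_i\}$. On the other hand $x_0\prec x_m$, so $\{x_0,x_m\}$ is not the free amalgam of its two vertices over the empty set. Conditions 2 and 3 now follow from Proposition~\ref{p:forking}.
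\end{proof}

\begin{theorem}\label{t:notample}
For finite $n$ the theory $T_n$ is not $(n+1)$-ample.
\end{theorem}

\begin{proof}
Let $a_0,\ldots,a_{n+1}$ satisfy conditions 1 and 2 over a set $S$. By Corollary~\ref{c:wei} we may assume that the $a_i$ are real tuples and that $S\leq\MM$. Put
\[
c=a_{n+1},\qquad A_i=\cl(Sa_i),\qquad B_i=\cl(Sa_0\ldots a_i),\qquad B_{-1}=S.
\]
Then $c\ind_{A_i}B_i$ for $0\leq i\leq n+1$. We will show that $c\ind_SB_0$ by applying Corollary~\ref{c:forking} to $W=\cl(B_0c)\setminus B_0$.

For $1\leq i\leq n$ the independence $c\ind_{A_{i+1}}B_{i+1}$ and condition 1 give
\[
\cl(B_{i-1}c)\cap B_i\ \subseteq\ \cl(B_{i-1}A_{i+1})\cap B_i\ =\ B_{i-1}.
\]
By induction $W$ is disjoint from $B_n$. So $W\subseteq\cl(B_ic)\setminus B_i$ for $0\leq i\leq n$, and Corollary~\ref{c:forking} yields
\begin{equation}\label{eq:proj}
\proj(z/B_i)\subseteq A_i\qquad\text{for }z\in W\text{ and }0\leq i\leq n.
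\end{equation}

By the same corollary, $A_1\cup(\cl(B_1c)\setminus B_1)$ is strong and contains $c$. Since $A_1\cap B_0=S$, its intersection with $\cl(B_0c)$ is $S\cup W$. So $S\cup W$ is strong and contains $c$.

It remains to show that $x_0\in S$ whenever $z\in W$ and $x_0\in\proj(z/B_0)$. If $x_0=z^{B_0}$, put $x_i=z^{B_i}$ for $1\leq i\leq n$. Otherwise $x_0\in\max(B_0\cap\dn z)$, and we successively choose $x_i\in\max(B_i\cap\dn z)$ with $x_{i-1}\preceq x_i$. Then
\[
x_0\succeq\ldots\succeq x_n\succ z\qquad\text{or}\qquad x_0\preceq\ldots\preceq x_n\prec z.
\]
There are only $n+1$ levels, so $x_i=x_{i+1}$ for some $i<n$. Take the least such $i$. By \eqref{eq:proj} and condition 1 we have $x_i\in A_i\cap A_{i+1}\subseteq B_{i-1}$. If $i>0$, the choice of $x_{i-1}$ forces $x_{i-1}=x_i$, contrary to the minimality of $i$. So $i=0$ and $x_0\in S$.

Thus $c\ind_SB_0$, and condition 3 fails.
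\end{proof}

\begin{corollary}\label{c:strict}
For every integer $n\geq1$ there is an $\omega$-categorical stable theory in a finite relational language which is $n$-ample and not $(n+1)$-ample. In particular, there are $\omega$-categorical stable theories which are not CM-trivial.
\end{corollary}

Stability cannot be improved to superstability here, by \cite{La,CHL}. In infinite dimension the points already carry the whole structure.

\begin{corollary}\label{c:onesorted}
There is a one-sorted $\omega$-categorical stable theory in a countable language which is $m$-ample for all $m$.
\end{corollary}

\begin{proof}
Work in $T_\omega$. Let $x\in V_j$ with $j>0$, and let $k>2w_j/w_0$. By amalgamating flags over $x$ we find distinct $p_1,\ldots,p_k\in V_0$ below $x$ such that $\{x,p_1,\ldots,p_k\}$ is strong. Suppose that another vertex $x'\in V_j$ lies above all the $p_i$. The ideal $I=\dn x\cap\dn x'$ contains the $p_i$ but not $x$. So $kw_0\leq\delta(I)\leq2w_j$ by Lemma~\ref{l:trace} and Remark~\ref{r:bound}, which is false.

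Thus every $V_j$ is the image of a $\emptyset$-definable subset of some $V_0^k$ under a $\emptyset$-definable map. Hence $M_\omega$ is bi-interpretable with the structure on $V_0$ given by all $\emptyset$-definable relations. The latter is $\omega$-categorical, stable and $m$-ample for all $m$ by Theorems~\ref{t:categorical}, \ref{t:stable} and~\ref{t:ample}.
\end{proof}

\section{Ranks and flats}\label{sec:ranks}

Flags also witness ampleness in any $\omega$-categorical supersimple theory of infinite rank. Their vertices are the flats of a regular type. For simple theories ampleness is usually stated with bounded closures \cite{PW}. This agrees with Definition~\ref{d:ample}, since supersimple theories eliminate hyperimaginaries \cite{BPW}. The case $m=2$ of the next result is the theorem of Evans and Wagner \cite{EW}.

\begin{theorem}\label{t:rank}
Let $T$ be $\omega$-categorical and supersimple. If $T$ is not $m$-ample for some $m\geq 1$, then every type in finitely many variables has finite SU-rank.
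\end{theorem}

\begin{proof}
Suppose that some type has infinite rank. Then there is a type $p$ of rank exactly $\omega$ over a finite set, which we name. Let $P$ be its set of realizations. For a set $X$ of imaginaries put
\[
\langle X\rangle=\{c\in P\colon\SU(c/X)<\omega\}=\{c\in P\colon c\text{ forks with }X\}.
\]
A type of rank $\omega$ is regular, so this operator induces a pregeometry on $P$ whose independence is forking independence. By a \emph{flat} we mean a closed set of finite dimension.

By $\omega$-categoricity a flat $G$ is definable over each of its bases. Its canonical parameter $a$ satisfies
\begin{equation}\label{eq:flat}
G\subseteq\langle a\rangle.
\end{equation}
Indeed, given $c\in G$ we can choose a basis $\bar b$ of $G$ with $\bar b\ind_ac$. Then $\SU(c/a)=\SU(c/\bar b)<\omega$.

\medskip\noindent
{\bf Claim:} \emph{Let $\bar b\bar c$ be a finite independent tuple from $P$. Then there is a $\bar b$-indiscernible sequence $(\bar c_j)_{j\in\Z}$, contained in a flat, with $\bar c_0=\bar c$ and $\bar c_1\ind\bar b\bar c_0$.}

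\medskip\noindent
\emph{Proof of Claim:} Write $\bar c=(c^1,\ldots,c^k)$. By $\omega$-categoricity there is a bound $N$ on the finite values of $\SU(c/\bar b\bar d)$, where $c\in P$ and $\bar d$ consists of at most $2k$ elements of $P$. Since $\SU(c^i/\bar b)=\omega$, there are finite tuples $e_i$ with $N<\SU(c^i/\bar be_i)<\omega$. We choose them successively with $e_i\ind_{\bar bc^i}\bar ce_1\ldots e_{i-1}$. Then the tuples $c^ie_i$ are independent over $\bar b$, so
\[
N<\SU(c^i/\bar b\bar ec^1\ldots c^{i-1})<\omega\qquad\text{for }1\leq i\leq k.
\]
Let $(\bar c_j)_{j\in\Z}$ be a Morley sequence in $\tp(\bar c/\bar b\bar e)$ with $\bar c_0=\bar c$. Each entry of $\bar c_1$ has rank greater than $N$ over $\bar b\bar c_0$ together with the preceding entries. By the choice of $N$ this rank is $\omega$. So $\bar c_1\ind\bar b\bar c_0$.

All entries of all $\bar c_j$ fork with the finite tuple $\bar b\bar e$. By supersimplicity they include no infinite independent set, so they lie in a flat. This proves the claim.

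\medskip
We construct flats $G_0\subseteq G_1\subseteq\ldots$ with nested bases, and we let $a_i$ be the canonical parameter of $G_i$. Put $G_{-1}=\emptyset$ and let $G_0$ have dimension $1$. Suppose that $\bar b$ and $\bar b\bar c$ are the chosen bases of $G_{i-1}$ and $G_i$. Then $a_{<i}\subseteq\dcl\eq(\bar b)$. Also $a_i\in\dcl\eq(a_{<i}\bar c)$, because $G_i$ is the closure of $G_{i-1}\cup\bar c$. Take $(\bar c_j)$ as in the claim and let $G_{i+1}$ be the flat spanned by $\bar b$ and all the $\bar c_j$. Extend $\bar b\bar c$ to a basis $\bar b\bar c\bar d$ of $G_{i+1}$. We check the conditions of Definition~\ref{d:ample}.

The flat $G_{i+1}$ is spanned by $\bar b$ and a finite segment of the sequence. By indiscernibility every translate of this segment has the same dimension over $\bar b$, so it spans $G_{i+1}$ over $\bar b$ as well. Hence $a_{<i}$ and $a_{i+1}$ lie in $Z=\acl\eq(\bar b\bar c_2\bar c_3\ldots)$. The sequence $(\bar c_j)_{j\leq1}$ is indiscernible over $Z$.

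Now let $e\in\acl\eq(a_{<i}a_i)\cap\acl\eq(a_{<i}a_{i+1})$. Then $e\in Z$ and $e\in\acl\eq(a_{<i}\bar c_0)$, so also $e\in\acl\eq(a_{<i}\bar c_1)$. Since $\bar c_1\ind_{a_{<i}}\bar c_0$, we get $e\in\acl\eq(a_{<i})$. This is condition 1.

Condition 2 holds because $a_{i+1}\in\dcl\eq(a_i\bar d)$ and $\bar d\ind a_{<i}a_i$.

Finally choose $c\in G_0$ with $c\ind_{a_0}a_m$. As $c\in G_m$, it forks with $a_m$ by \eqref{eq:flat}. By transitivity $a_0$ forks with $a_m$. So $T$ is $m$-ample for every $m$.
\end{proof}

\end{document}
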